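\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sHom}{\mathcal{H}\mathrm{om}}
\newcommand{\GOR}{\mathcal{G}\mathrm{or}}
\newcommand{\SYM}{\mathcal{S}\mathrm{ym}}
\newcommand{\dg}{\rightsquigarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
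\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Hyp}{Hyp}

\title{Common degenerations of Calabi--Yau varieties and Reid's fantasy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every simply connected Calabi--Yau threefold has a common degeneration with one fixed threefold, Schoen's fiber product of rational elliptic surfaces. The limit is not reduced, but it is Gorenstein, its dualizing sheaf is trivial, and it has $H^1(\sO)=H^2(\sO)=0$. Calabi--Yau threefolds and their limits of this kind form exactly two connected components, the second of which comes from \'etale quotients of abelian threefolds. In every dimension, we prove that the moduli stack of Gorenstein Calabi--Yau schemes with given numbers $h^i(\sO)$ is connected, and we determine the connected components when these numbers are allowed to jump.
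\end{abstract}

\maketitle
\tableofcontents
\parskip 0.2cm

\section{Introduction}

In this paper we apply a degeneration from the $\A^1$-homotopy theory of finite algebras to the moduli of Calabi--Yau varieties. Schemes in the introduction are over $\C$, although most of the paper works in any characteristic other than $2$.

Calabi--Yau threefolds fall into a very large number of deformation families, and it is not known whether this number is finite. Reid speculated that the families join into a single moduli space once singular and non-K\"ahler threefolds are admitted \cite{Reid}. Large classes of examples have since been linked by contractions and smoothings: complete intersections in products of projective spaces \cite{GH}, and hypersurfaces in weighted projective spaces and toric varieties \cite{ACJM,CGGK,KS}. These arguments start from a construction of the threefolds, so they do not apply to an arbitrary one. Hartshorne's connectedness theorem \cite{Har} does apply to arbitrary subschemes of $\P^N$ with a given Hilbert polynomial. However, its paths go through schemes with embedded components, where the Calabi--Yau condition is lost.

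We prove connectedness theorems that apply to all Calabi--Yau varieties and keep the Calabi--Yau condition along the way. By a \emph{Calabi--Yau scheme} of dimension $n\geq 1$ we mean a projective Cohen--Macaulay scheme $X$ of pure dimension $n$ such that
\[
\dim H^0(X,\sO_X)=1\qquad\text{and}\qquad \omega_X\simeq\sO_X.
\]
In particular, $X$ is Gorenstein. We write $h^i(X)=\dim H^i(X,\sO_X)$, and we call $X$ \emph{strict} if $h^i(X)=0$ for $0<i<n$. A \emph{Calabi--Yau threefold} is a smooth strict Calabi--Yau scheme of dimension $3$. We write $X\dg X_0$ if there is a flat projective family over $\A^1$ that is isomorphic to $X\times\Gm$ over $\Gm$ and has fiber $X_0$ over the origin.

Fix a smooth complete intersection
\[
Z\subset\P^2\times\P^2\times\P^1
\]
of divisors of degrees $(3,0,1)$ and $(0,3,1)$. This is Schoen's Calabi--Yau threefold \cite{Schoen}. Our first main result, Theorem~\ref{thm:threefolds}, says that for every Calabi--Yau threefold $X$ that is not an \'etale quotient of an abelian threefold, there is a strict Calabi--Yau scheme $X_0$ with
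\begin{equation}\label{eq:main}
X\dg X_0\qquad\text{and}\qquad Z\dg X_0.
\end{equation}
This covers all simply connected $X$, including the rigid ones. Thus one can pass from any simply connected Calabi--Yau threefold to any other by degenerating and smoothing twice. Doing so once is not enough in general, and the quotients of abelian threefolds are a true exception: the smoothable strict Calabi--Yau schemes of dimension $3$ form exactly two connected components.

\begin{rem}
The scheme $X_0$ is irreducible but not reduced; it is a thickening of $\P^3$, with equations given in Remark~\ref{rem:equations}. So \eqref{eq:main} is a form of Reid's fantasy in which the singularities are only required to be Gorenstein. We do not prove the usual forms of the conjecture, which ask for conifold transitions or for canonical singularities.
\end{rem}

To prove \eqref{eq:main}, we write $X$ as a finite flat cover of projective space and degenerate its sheaf of algebras. The model for this step is the theorem of Hoyois, Jelisiejew, Nardin, Totaro and Yakerson that the stack of finite flat algebras of degree $d$ is $\A^1$-equivalent to the stack of vector bundles of rank $d-1$ \cite[Theorem 2.1]{HJNTY}. Their Rees algebra contracts every algebra to a square-zero extension, which is not Gorenstein for $d>2$. We use the self-dual variant of this contraction, in the spirit of \cite{HJNY}, whose limit remembers a vector bundle with a symmetric bilinear form. For a sufficiently ample Calabi--Yau cover of $\P^n$, this bundle and its form turn out to depend only on numerical data. As a result, two polarized Calabi--Yau schemes with the same Hilbert polynomial and the same numbers $h^i$ have a common degeneration, see Theorem~\ref{thm:common}. It then remains to observe that the ample cone of $Z$ realizes, up to scaling, every Hilbert polynomial that we need.

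In arbitrary dimension we replace $Z$ by a singular Calabi--Yau scheme carrying two polarizations whose Hilbert polynomials are prescribed up to scaling. This gives our second main result, Theorem~\ref{thm:connected}: the Calabi--Yau schemes of dimension $n$ with given numbers $h^i$ form a single connected component, and any two of them are joined by a chain of four affine lines. In particular, the moduli stack of strict Calabi--Yau schemes is connected in every dimension.

In Section~\ref{sec:components} we let the numbers $h^i$ jump and find a complete set of invariants. For $n\geq 3$ the answer is as follows:
\begin{center}
\begin{tabular}{lll}
$n \bmod 4$ & complete invariant & set of values\\
\toprule
$0$ & $\chi(\sO_X)$ & $\Z$\\
$1$ & $\sum_{i<n/2}h^i(X) \bmod 2$ & $\Z/2$\\
$2$ & $\chi(\sO_X)$ & $2\Z$\\
$3$ & none & $0$
\end{tabular}
\end{center}
These are the groups $\pi_{2n}\mathrm{KO}$. For example, an abelian threefold, the product of a K3 surface and an elliptic curve, and a quintic threefold all lie in the same component. Section~\ref{sec:fano} gives common degenerations for Fano varieties and for surfaces of general type.

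Nonreduced limits of K3 surfaces, called K3 carpets, were studied by Bayer--Eisenbud \cite{BE} and Gallego--Purnaprajna \cite{GP}. They have multiplicity two, while our limits have large multiplicity.

\subsubsection*{Notation and terminology}
We work over an algebraically closed field $k$ of characteristic different from $2$. A \emph{family} is a flat proper morphism to a $k$-scheme of finite type that is projective locally on the base. Two members of a class of projective schemes lie in the same \emph{connected component} of that class if they are joined by a finite chain of families over connected bases, all of whose closed fibers belong to the class. A scheme is \emph{smoothable} if it is a fiber of a family over a smooth connected curve whose general fiber is smooth.

The Hilbert polynomial of $(X,L)$ is $j\mapsto\chi(X,L^j)$. A coherent sheaf is \emph{acyclic} if all its cohomology groups, including $H^0$, vanish. On $\P^n$ we write $\Omega^i$ for the sheaf of $i$-forms and $\omega$ for $\Omega^n=\sO(-n-1)$.

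\section{The stacks $\GOR$ and $\SYM$ are $\A^1$-equivalent}

Let $Y$ be a $k$-scheme and $\sL$ a line bundle on $Y$. A \emph{symmetric bundle} is a vector bundle $V$ on $Y$ with a perfect symmetric bilinear form $b\colon V\otimes V\to\sL$. An \emph{isotropic Gorenstein algebra} is a finite locally free commutative $\sO_Y$-algebra $\sA$ of everywhere positive rank, with a linear map $\varphi\colon\sA\to\sL$ such that $\varphi(1)=0$ and the form $(x,y)\mapsto\varphi(xy)$ is perfect. For a $k$-scheme $T$, we denote by $\SYM(T)$ and $\GOR(T)$ the groupoids of these objects on $Y\times T$.

Define $\alpha\colon\SYM\to\GOR$ by $\alpha(V)=\sO\oplus V\oplus\sL$, with multiplication
\begin{equation}\label{eq:product}
(f,v,s)(f',v',s')=\bigl(ff',\ fv'+f'v,\ fs'+f's+b(v,v')\bigr)
\end{equation}
and with $\varphi$ the last projection. In the other direction, let $(\sA,\varphi)$ be an isotropic Gorenstein algebra. Then $\sO\cdot1$ is an isotropic line subbundle of $\sA$, and its orthogonal is $\ker\varphi$. Hence
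\[
\beta(\sA,\varphi)=\ker\varphi/(\sO\cdot 1)
\]
is a symmetric bundle, and we get a morphism $\beta\colon\GOR\to\SYM$.

\begin{thm}\label{thm:rees}
The morphisms $\alpha$ and $\beta$ are inverse $\A^1$-homotopy equivalences. More precisely, $\beta\alpha\simeq\mathrm{id}$, and each $(\sA,\varphi)\in\GOR(T)$ functorially determines an object of $\GOR(T\times\A^1)$ that is $(\sA,\varphi)$ at $t=1$, is $\alpha\beta(\sA,\varphi)$ at $t=0$, and whose underlying algebra over $T\times\Gm$ is the pullback of $\sA$.
\end{thm}

This is a self-dual version of \cite[Theorem 2.1]{HJNTY}. For trivial $\sL$, degenerations of Gorenstein algebras to algebras of the form \eqref{eq:product} were used by Hoyois, Jelisiejew, Nardin and Yakerson to describe hermitian K-theory \cite{HJNY}. We include the proof because we need the twist by $\sL$.

\begin{proof}
The isomorphism $\beta\alpha\simeq\mathrm{id}$ is clear. Filter $\sA$ by
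\[
\sA_0=\sO\cdot1,\qquad \sA_1=\ker\varphi,\qquad \sA_i=\sA\quad(i\geq2).
\]
Then $\sA_i\sA_j\subset\sA_{i+j}$. The map $\varphi$ is surjective because the form is perfect, so the graded pieces are the vector bundles $\sO$, $V=\beta(\sA,\varphi)$ and $\sL$. The associated graded algebra is $\alpha(V)$. Let
\[
\Rees(\sA)=\bigoplus_{i\geq0}\sA_it^i\subset\sA[t].
\]
Splitting the filtration locally, as in \cite[Lemma 2.2]{HJNTY}, shows that $\Rees(\sA)$ is finite locally free over $\sO[t]$. Its quotient by $t$ is $\alpha(V)$, and inverting $t$ gives $\sA[t^{\pm1}]$.

Since $\varphi$ vanishes on $\sA_1$, the formula $\tilde\varphi(xt^i)=\varphi(x)t^{i-2}$ defines an $\sO[t]$-linear map $\tilde\varphi\colon\Rees(\sA)\to\sL[t]$ with $\tilde\varphi(1)=0$. Where $t$ is invertible it is a unit multiple of $\varphi$. Modulo $t$ it is the projection $\alpha(V)\to\sL$. So the associated bilinear form is perfect at every point, and $(\Rees(\sA),\tilde\varphi)$ is the required object.
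\end{proof}

We shall also apply the formula \eqref{eq:product} over a singular base. Let $Y$ be a projective Cohen--Macaulay scheme of pure dimension $n\geq1$. Recall that $N\mapsto N^D=\sHom(N,\omega_Y)$ is an exact duality on maximal Cohen--Macaulay sheaves, that is, on coherent sheaves of depth $n$ at all closed points of their support, and that $H^i(N^D)$ is dual to $H^{n-i}(N)$. A \emph{symmetric sheaf} on $Y$ is a maximal Cohen--Macaulay sheaf $V$ with a symmetric form $V\otimes V\to\omega_Y$ inducing $V\simeq V^D$. One example is the hyperbolic sheaf $\Hyp(N)=N\oplus N^D$. By duality for a closed immersion, another is the direct image of a symmetric sheaf on an $n$-dimensional Cohen--Macaulay closed subscheme of $Y$.

\begin{lem}\label{lem:XV}
Suppose that $R\Gamma(Y,\sO_Y)=k$, and let $V$ be a symmetric sheaf on $Y$ with $H^0(V)=0$. Then
\[
X(V)=\Spec_Y(\sO_Y\oplus V\oplus\omega_Y),
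\]
with multiplication \eqref{eq:product}, is a Calabi--Yau scheme, and $h^i(X(V))=\dim H^i(V)$ for $0<i<n$.
\end{lem}

\begin{proof}
The sheaf $\sA=\sO_Y\oplus V\oplus\omega_Y$ is maximal Cohen--Macaulay, so $X(V)$ is Cohen--Macaulay of pure dimension $n$. Its dualizing sheaf corresponds to the $\sA$-module $\sA^D$. The $\sA$-linear map $\sA\to\sA^D$ that sends $1$ to the last projection is the sum of the isomorphisms $\sO_Y\simeq\omega_Y^D$, $V\simeq V^D$ and $\omega_Y\simeq\sO_Y^D$. Finally, the cohomology of $\sO_Y$ is $k$ in degree $0$, and that of $\omega_Y$ is $k$ in degree $n$.
\end{proof}

\section{Common degenerations of Calabi--Yau schemes}

The main result of this section is the following numerical criterion.

\begin{thm}\label{thm:common}
Let $X$ and $X'$ be Calabi--Yau schemes of dimension $n$ with $h^i(X)=h^i(X')$ for all $i$. Consider the following conditions:
\begin{enumerate}
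\item there are ample line bundles $L$ on $X$ and $L'$ on $X'$ with the same Hilbert polynomial;
\item there is a Calabi--Yau scheme $X_0$, with the same numbers $h^i$, such that $X\dg X_0$ and $X'\dg X_0$.
\end{enumerate}
Then \textup{(1)} implies \textup{(2)}. The converse holds if $h^2(X)=0$, for example if $X$ is strict and $n\geq3$.
\end{thm}

We first attach a symmetric bundle on $\P^n$ to a Calabi--Yau scheme. For use in Section~\ref{sec:fano}, we allow the dualizing sheaf to be a power of the polarization.

\begin{prop}\label{prop:cover}
Let $X$ be a projective Cohen--Macaulay scheme of pure dimension $n\geq1$, and let $L$ be an ample globally generated line bundle with $\omega_X\simeq L^a$, where $a\geq-n$. Put $\sL=\sO_{\P^n}(-n-1-a)$. Then there are a finite flat morphism $\pi\colon X\to\P^n$ with $\pi^*\sO(1)\simeq L$ and an $\sL$-valued symmetric bundle $V$ on $\P^n$ such that
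\[
\pi_*\sO_X\simeq\sO\oplus V\oplus\sL\ \text{ as $\sO$-modules},\qquad X\dg\Spec_{\P^n}\alpha(V).
\]
\end{prop}

\begin{proof}
Any $n+1$ general sections of $L$ have no common zero. They define a morphism $\pi$, which is finite because $L$ is ample, and flat because $X$ is Cohen--Macaulay of pure dimension $n$. Let $\sA=\pi_*\sO_X$. Duality for $\pi$ gives an isomorphism of $\sA$-modules $\sHom(\sA,\omega)\simeq\sA(a)$, that is, $\sA\simeq\sHom(\sA,\sL)$. Let $\varphi\colon\sA\to\sL$ be the image of $1$. The form $\varphi(xy)$ is then perfect. Moreover $\varphi(1)=0$, because $\sL$ has no nonzero global section. Thus $(\sA,\varphi)$ is an isotropic Gorenstein algebra. With $V=\beta(\sA,\varphi)$, the relative spectrum of the algebra in Theorem~\ref{thm:rees} is the required degeneration.

The unit $\sO\to\sA$ has a linear retraction. In characteristic zero this is given by the trace. In general, a regular ring containing a field is a direct summand of every module-finite extension ring \cite{Hoc}. We apply this to $k[x_0,\dots,x_n]\subset\bigoplus_{j\geq0}H^0(X,L^j)$ and take the degree zero part of a retraction. Since $\varphi$ is the transpose of the unit, it has a section. The filtration $\sO\subset\ker\varphi\subset\sA$ is therefore split.
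\end{proof}

The next lemma is a special case of the structure theorem for maximal Buchsbaum modules \cite{Goto}. We give a direct proof from Horrocks' theorem, which says that a vector bundle $V$ on $\P^n$ with $H^i(V(j))=0$ for $0<i<n$ and all $j$ is a sum of line bundles \cite{Hor}.

\begin{lem}\label{lem:bundle}
Let $V$ be a vector bundle on $\P^n$ such that $H^0(V)=H^n(V)=0$, and $H^i(V(j))=0$ for $0<i<n$ and $j\neq0$. Put $h^i=\dim H^i(V)$. Then
\[
V\simeq\bigoplus_{i=1}^{n-1}(\Omega^i)^{\oplus h^i}\oplus\bigoplus_{l=1}^n\sO(-l)^{\oplus a_l}
\]
for some $a_l\geq0$. In particular, $V$ is determined up to isomorphism by the numbers $h^i$ and its Hilbert polynomial.
\end{lem}

\begin{proof}
We use the Koszul sequences
\begin{equation}\label{eq:koszul}
0\to\Omega^p\to\textstyle\bigwedge^p k^{n+1}\otimes\sO(-p)\to\Omega^{p-1}\to0.
\end{equation}
Recall that $\End(\Omega^i)=k$ and that the cohomology of $\Omega^i$ is $k$ in degree $i$. Fix $0<i<n$ and consider the connecting maps
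\[
\Hom(\Omega^i,V)\to\Ext^1(\Omega^{i-1},V)\to\dots\to\Ext^i(\sO,V)=H^i(V).
\]
For $0\leq q<i$, the cokernel of the map with source $\Ext^q(\Omega^{i-q},V)$ embeds in a sum of copies of $H^{q+1}(V(i-q))$, which is zero. So the composite is surjective. By naturality, it sends $f$ to the image under $f$ of a fixed generator of $H^i(\Omega^i)$. Hence there is a map $(\Omega^i)^{\oplus h^i}\to V$ that is bijective on $H^i$.

By Serre duality, $V^D$ satisfies the hypotheses of the lemma, and $(\Omega^{n-i})^D\simeq\Omega^i$. Applying the previous step to $V^D$ and $n-i$, and dualizing, we get a map $V\to(\Omega^i)^{\oplus h^i}$ that is bijective on $H^i$. The composite of the two maps is a matrix of scalars acting bijectively on $H^i$, so it is invertible. Thus $(\Omega^i)^{\oplus h^i}$ is a direct summand of $V$. Its complement satisfies the hypotheses again and has no $H^i$.

After doing this for each $i$, we are left with a sum of line bundles by Horrocks' theorem. Their degrees lie between $-n$ and $-1$, since $H^0(V)=H^n(V)=0$. The last assertion holds because $\sO(-1),\dots,\sO(-n)$ have linearly independent Hilbert polynomials.
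\end{proof}

The following two lemmas are standard.

\begin{lem}\label{lem:form}
Let $V$ be a vector bundle and $\sL$ a line bundle on $\P^n$. Any two perfect symmetric forms $b,b'\colon V\otimes V\to\sL$ are isometric.
\end{lem}

\begin{proof}
Write $b'(v,w)=b(uv,w)$, where $u$ is an automorphism of $V$ that is self-adjoint for $b$. The algebra $k[u]\subset\End(V)$ is finite-dimensional, and $u$ is a unit in it. As $k$ is algebraically closed of characteristic different from $2$, Hensel's lemma gives $s\in k[u]$ with $s^2=u$. Then $s$ is self-adjoint, so $b'(v,w)=b(sv,sw)$.
\end{proof}

\begin{lem}\label{lem:extend}
Let $\sX\to T$ be a family over a smooth connected curve, and let $X_0$ be a closed fiber with $H^2(X_0,\sO)=0$. For every ample line bundle $L_0$ on $X_0$, all but finitely many closed fibers carry an ample line bundle with the same Hilbert polynomial as $L_0$.
\end{lem}

\begin{proof}
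The obstructions to extending $L_0$ to the infinitesimal neighborhoods of $X_0$ lie in $H^2(X_0,\sO)$. By Grothendieck's existence theorem and Artin approximation \cite{Artin}, $L_0$ therefore extends over an \'etale neighborhood of the given point of $T$. After shrinking the neighborhood, the extension is ample on the fibers and has constant Hilbert polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:common}]
Assume (1). We replace $L$ and $L'$ by the same large power, so that they are very ample and their positive powers have no higher cohomology. By Serre duality, $H^i(X,L^j)=0$ for $0<i<n$ and $j\neq0$, and likewise for $X'$. Proposition~\ref{prop:cover} with $a=0$ gives $\omega$-valued symmetric bundles $V$ and $V'$ on $\P^n$ with
\[
X\dg X(V),\qquad X'\dg X(V').
\]
From $\pi_*\sO_X\simeq\sO\oplus V\oplus\omega$ we get $H^i(V(j))\simeq H^i(X,L^j)$ for $0<i<n$. We also get $H^0(V)=H^n(V)=0$, because $h^0(X)=h^n(X)=1$. The same holds for $V'$, and the two bundles have the same Hilbert polynomial. They are isomorphic by Lemma~\ref{lem:bundle}, and then isometric by Lemma~\ref{lem:form}. So $X_0=X(V)\simeq X(V')$, which is a Calabi--Yau scheme with the required numbers $h^i$ by Lemma~\ref{lem:XV}.

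Conversely, assume (2) and $h^2(X)=0$. Choose an ample line bundle on $X_0$ and apply Lemma~\ref{lem:extend} to both degenerations.
\end{proof}

\begin{rem}\label{rem:equations}
If $X$ is strict, then $V=\bigoplus_{l=1}^n\sO(-l)^{\oplus a_l}$ with $a_l=a_{n+1-l}$, and the limit is
\[
X_0=\Proj k[x_0,\dots,x_n,v_1,\dots,v_r,w]\big/\bigl(v_iv_j-\delta_{i+j,r+1}\,w,\ \ v_iw,\ \ w^2\bigr).
\]
Here the $x_i$ have degree $1$, the $v_i$ are listed in increasing order of degree with $a_l$ of them in degree $l$, and $w$ has degree $n+1$. These equations define a flat scheme over $\Z$ whose geometric fibers are strict Calabi--Yau schemes. So in odd characteristic every strict Calabi--Yau scheme degenerates to one that lifts to characteristic zero, although it need not lift itself \cite{Hir}.
\end{rem}

\section{Consequences for Calabi--Yau threefolds}

In this section $k=\C$, and $Z\subset\P^2\times\P^2\times\P^1$ is any smooth complete intersection of divisors of degrees $(3,0,1)$ and $(0,3,1)$. Following Oguiso and Sakurai \cite{OS}, we say that a Calabi--Yau threefold is \emph{of type~A} if it is an \'etale quotient of an abelian threefold. Such threefolds exist, see \emph{loc.\ cit.}, and they have infinite fundamental group.

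\begin{thm}\label{thm:threefolds}\leavevmode
\begin{enumerate}
\item For every Calabi--Yau threefold $X$ not of type~A, there is a strict Calabi--Yau scheme $X_0$ with $X\dg X_0$ and $Z\dg X_0$.
\item Any two Calabi--Yau threefolds of type~A degenerate to a common strict Calabi--Yau scheme.
\item The class of smoothable strict Calabi--Yau schemes of dimension $3$ has exactly two connected components.
\end{enumerate}
\end{thm}

For an ample line bundle $L$ on a Calabi--Yau threefold $X$, the Riemann--Roch theorem reads
\begin{equation}\label{eq:RR}
\chi(X,L^j)=\frac{L^3}{6}\,j^3+\frac{c_2(X)\cdot L}{12}\,j.
\end{equation}
We use the following consequence of Yau's theorem \cite{Yau}, see \cite[Chapter IV, \S4]{Kob}: one has $c_2(X)\cdot L\geq0$, with equality if and only if $X$ is of type~A. The property of $Z$ that matters is that all polynomials \eqref{eq:RR} with positive coefficients occur on it, up to scaling.

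\begin{lem}\label{lem:schoen}
The variety $Z$ is a Calabi--Yau threefold. For all positive rational numbers $p$ and $q$, there are an integer $m\geq1$ and an ample line bundle $M$ on $Z$ with
\[
\chi(Z,M^j)=p\,(mj)^3+q\,(mj).
\]
\end{lem}

\begin{proof}
The canonical bundle is trivial by adjunction. In the Koszul resolution
\[
0\to\sO(-3,-3,-2)\to\sO(-3,0,-1)\oplus\sO(0,-3,-1)\to\sO\to\sO_Z\to0,
\]
the sheaves $\sO(-3,0,-1)$ and $\sO(0,-3,-1)$ are acyclic, and the first term is the canonical bundle of the ambient fivefold. Hence $h^0(Z)=1$ and $h^1(Z)=h^2(Z)=0$.

Put $e_\pm(a)=(a^2\pm3a+2)/2$, so that $\chi(\P^2,\sO(a))=e_+(a)$ and $\chi(\P^2,\sO(a-3))=e_-(a)$. The same resolution gives
\begin{align*}
\chi(\sO_Z(a,b,c))&=e_+(a)e_+(b)(c+1)-\bigl(e_-(a)e_+(b)+e_+(a)e_-(b)\bigr)c+e_-(a)e_-(b)(c-1)\\
&=9abc+\tfrac32\,ab(a+b)+3(a+b).
\end{align*}
Choose positive rational numbers $a$ and $b$ with $3(a+b)=q$, taking $b$ so small that $\frac32ab(a+b)<p$. Then the linear equation
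\[
9abc+\tfrac32\,ab(a+b)=p
\]
has a positive rational solution $c$. Let $m$ be a common denominator of $a$, $b$ and $c$, and take $M=\sO_Z(ma,mb,mc)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
(1) Choose an ample line bundle $L$ on $X$. Both coefficients in \eqref{eq:RR} are positive. By Lemma~\ref{lem:schoen}, some power of $L$ has the Hilbert polynomial of an ample line bundle on $Z$. Now apply Theorem~\ref{thm:common}.

(2) Let $X$ and $X'$ be of type~A. Their Hilbert polynomials have no linear term, so by Theorem~\ref{thm:common} it suffices to find ample rational classes of the same volume. We show that every positive rational number is the volume of an ample rational class on $X$.

Write $X=A/G$, where $A$ is an abelian threefold and $G$ acts freely and contains no translations. By \cite[Theorem 0.1]{OS}, $G$ is $(\Z/2)^2$ or the dihedral group of order $8$. The representation of $G$ on $H^0(A,\Omega^1_A)$ has dimension $3$, so it contains a character $\epsilon$, which takes values in $\{\pm1\}$. This character has multiplicity one, since otherwise there would be an invariant $2$-form, contradicting $h^2(X)=0$. The image of the endomorphism $\sum_g\epsilon(g)g_0$ of $A$, where $g_0$ is the linear part of $g$, is therefore an elliptic curve $E$. The fiber class of $A\to E$ is $G$-invariant, so it descends to a nonzero nef rational class $F$ on $X$ with $F^2=0$.

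Let $L$ be an ample class on $X$. On $A$, the classes $L$ and $F$ are a positive definite hermitian form and a positive semidefinite hermitian form of rank one. Hence, for rational $\tau$, the class $L+\tau F$ has at least two positive eigenvalues, and it is ample if and only if its volume
\[
(L+\tau F)^3=L^3+3\tau\,L^2\cdot F
\]
is positive. Since $L^2\cdot F>0$, this volume takes every positive rational value.

(3) By semicontinuity, a smoothable strict Calabi--Yau scheme lies in the same component as a Calabi--Yau threefold. The limits in (1) and (2) are smoothable by construction. So there are at most two components.

To separate them, let $X_0$ be smoothable and strict, and choose a smoothing. After shrinking the base curve, we may assume that the family is projective and that all other fibers are Calabi--Yau threefolds. By \eqref{eq:RR}, applied to a relatively ample line bundle, either all of these fibers are of type~A or none is. By Lemma~\ref{lem:extend}, the linear term of $\chi(X_0,L_0^j)$ vanishes for every ample $L_0$ in the first case, and for no ample $L_0$ in the second. Thus the vanishing of this term is a property of $X_0$ alone. It is locally constant in families of smoothable strict Calabi--Yau schemes, because Hilbert polynomials are. It holds for threefolds of type~A and fails for $Z$.
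\end{proof}

\begin{rem}
For a quintic threefold $X$, the line bundles $\sO_X(54)$ and $\sO_Z(72,3,55)$ both have Hilbert polynomial $131220j^3+225j$.

The passage through a third threefold cannot be avoided. If $X$ has Picard number one, the ratio $(c_2(X)\cdot L)^3/L^3$ does not depend on the ample class $L$. It equals $50^3/5$ for a quintic and $54^3/9$ for an intersection of two cubics in $\P^5$. By Theorem~\ref{thm:common}, these two threefolds do not degenerate to a common strict Calabi--Yau scheme.
\end{rem}

\section{Connectedness in every dimension}

We return to an algebraically closed field $k$ of characteristic different from $2$.

\begin{thm}\label{thm:connected}
Let $X$ and $X'$ be Calabi--Yau schemes of dimension $n$ with $h^i(X)=h^i(X')$ for all $i$. Then there are Calabi--Yau schemes $W$, $X_0$ and $X_0'$, with the same numbers $h^i$, such that
\[
X\dg X_0,\qquad W\dg X_0,\qquad W\dg X_0',\qquad X'\dg X_0'.
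\]
In particular, the class of strict Calabi--Yau schemes of dimension $n$ is connected.
\end{thm}

We shall construct $W$ by Lemma~\ref{lem:XV}, over a base that contains two copies of $\P^n$ on which the degrees of a polarization can be chosen independently. Fix a flag of coordinate subspaces $\P^0\subset\P^1\subset\dots\subset\P^n$, and let
\[
Y=Y_0\cup\dots\cup Y_n\subset\P^n\times\P^n,\qquad Y_i=\P^i\times\P^{n-i},
\]
with the reduced structure. This is the familiar degeneration of the diagonal. The line bundle $\sO_Y(a,b)$ restricts to $\sO(a)$ on $Y_n\simeq\P^n$ and to $\sO(b)$ on $Y_0\simeq\P^n$.

\begin{lem}\label{lem:Y}
The scheme $Y$ is Cohen--Macaulay and $R\Gamma(Y,\sO_Y)=k$. The ideal $N\subset\sO_Y$ of $Y_n$ is an acyclic maximal Cohen--Macaulay sheaf.
\end{lem}

\begin{proof}
Put $Y_{\leq i}=Y_0\cup\dots\cup Y_i$. All the subschemes involved are defined by squarefree monomials, so $Y_{\leq i}\cap Y_{i+1}=\P^i\times\P^{n-i-1}$ as schemes. We get exact sequences
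\[
0\to\sO_{Y_{\leq i+1}}\to\sO_{Y_{\leq i}}\oplus\sO_{Y_{i+1}}\to\sO_{\P^i\times\P^{n-i-1}}\to0.
\]
The last term has depth $n-1$ and cohomology $k$. The claims about $Y$ follow by induction on $i$. The claims about $N$ follow from the sequence $0\to N\to\sO_Y\to\sO_{Y_n}\to0$.
\end{proof}

Let $\Lambda$ be the lattice of integer-valued polynomials $R$ of degree at most $n$ such that $R(0)=0$ and $R(-j)=(-1)^nR(j)$. By Serre duality, it contains the Hilbert polynomial of every acyclic symmetric sheaf in dimension $n$.

\begin{lem}\label{lem:cone}
There is an open cone $\Gamma\subset\Lambda\otimes\mathbf{R}$, containing the polynomial $j^n$, such that every element of $\Gamma\cap\Lambda$ is the Hilbert polynomial of an acyclic $\omega$-valued symmetric bundle on $\P^n$.
\end{lem}

\begin{proof}
The polynomials $B_l(j)=\chi(\P^n,\sO(j-l))=\binom{j+n-l}{n}$, for $1\leq l\leq n$, form a basis of the group of integer-valued polynomials of degree at most $n$ that vanish at $0$. They satisfy $(-1)^nB_l(-j)=B_{n+1-l}(j)$. So $\Lambda$ consists of the sums $\sum a_lB_l$ with integer coefficients $a_l=a_{n+1-l}$. Let $\Gamma$ be the cone where all $a_l$ are positive. For a lattice point of $\Gamma$, the bundle $\bigoplus\sO(-l)^{\oplus a_l}$ is acyclic, and pairing $\sO(-l)$ with $\sO(l-n-1)$ makes it symmetric. Finally, Worpitzky's identity expresses $j^n$ as $\sum a_lB_l$, where the $a_l$ are the Eulerian numbers. These are positive.
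\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
Choose very ample line bundles $L$ on $X$ and $L'$ on $X'$. Let $P$ and $P'$ be their Hilbert polynomials, with leading coefficients $p,p'>0$. We have $P(0)=P'(0)$, and by Serre duality $P-P(0)$ and $P'-P(0)$ lie in $\Lambda$. Let $V$ be the symmetric bundle on $\P^n$ attached to $(X,L)$ by Proposition~\ref{prop:cover}. Thus $H^0(V)=0$, $\dim H^i(V)=h^i(X)$ for $0<i<n$, and $\sO\oplus V\oplus\omega$ has Hilbert polynomial $P$.

Let $e\geq1$ be an integer, and let $U_1$ and $U_2$ be acyclic symmetric bundles on $\P^n$ with Hilbert polynomials $R_1$ and $R_2$, all to be chosen below. Write $\iota_1$ and $\iota_2$ for the inclusions of $Y_n$ and $Y_0$ in $Y$, and put
\[
W=X\bigl(\Hyp(N)^{\oplus(e-1)}\oplus\iota_{1*}(V\oplus U_1)\oplus\iota_{2*}U_2\bigr).
\]
By Lemmas \ref{lem:XV} and~\ref{lem:Y}, $W$ is a Calabi--Yau scheme with $h^i(W)=h^i(X)$ for all $i$.

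Let $H$ and $H'$ be the pullbacks to $W$ of $\sO_Y(1,1)$ and $\sO_Y(1,2)$. They are ample. Let $Q,Q'\in\Lambda$ be the Hilbert polynomials of $\Hyp(N)$ for these two polarizations. In the Grothendieck group of coherent sheaves on $Y$ we have
\[
[\sO_Y]+[\omega_Y]=[\Hyp(N)]+[\iota_{1*}(\sO\oplus\omega)].
\]
It follows that
\begin{align*}
\chi(W,H^j)&=eQ(j)+P(j)+R_1(j)+R_2(j),\\
\chi(W,H'^j)&=eQ'(j)+P(j)+R_1(j)+R_2(2j).
\end{align*}
By Theorem~\ref{thm:common}, it suffices to make these polynomials equal to $P(mj)$ and $P'(m'j)$ for some positive integers $m$ and $m'$. This amounts to the equations
\begin{equation}\label{eq:system}
\begin{aligned}
R_2(2j)-R_2(j)&=P'(m'j)-P(mj)-e\bigl(Q'(j)-Q(j)\bigr),\\
R_1(j)&=P(mj)-P(j)-eQ(j)-R_2(j).
\end{aligned}
\end{equation}

The endomorphism $R(j)\mapsto R(2j)-R(j)$ of $\Lambda$ is injective, because it multiplies $j^i$ by $2^i-1$. Fix $e$ such that its image contains $e\Lambda$. Next, fix positive integers $u$ and $u'$ with
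\[
pu^n<p'u'^n<2^npu^n,
\]
and take $m=su$ and $m'=su'$. If $s$ is sufficiently divisible, then $P'(m'j)-P(mj)$ lies in $e\Lambda$, so \eqref{eq:system} has a unique solution $R_1,R_2\in\Lambda$. As $s$ tends to infinity,
\[
\frac{R_1(j)}{s^n}\longrightarrow\frac{2^npu^n-p'u'^n}{2^n-1}\,j^n,\qquad
\frac{R_2(j)}{s^n}\longrightarrow\frac{p'u'^n-pu^n}{2^n-1}\,j^n.
\]
Both limits are positive multiples of $j^n$. So $R_1$ and $R_2$ lie in $\Gamma$ for large $s$, and Lemma~\ref{lem:cone} provides the bundles $U_1$ and $U_2$.
\end{proof}

\section{The connected components of the stack of all Calabi--Yau schemes}\label{sec:components}

For a Calabi--Yau scheme $X$ of dimension $n$, define
\[
\kappa(X)=\begin{cases}
\chi(\sO_X)\in\Z&\text{if $n$ is even},\\
\sum_{i<n/2}h^i(X)\in\Z/2&\text{if $n\equiv1\pmod4$},\\
0&\text{if $n\equiv3\pmod4$}.
\end{cases}
\]

\begin{thm}\label{thm:components}
Two Calabi--Yau schemes of dimension $n$ lie in the same connected component of the class of all Calabi--Yau schemes if and only if they have the same invariant $\kappa$. For $n\geq3$, the set of values of $\kappa$ is $\Z$, $\Z/2$, $2\Z$ or $0$, according as $n\equiv0,1,2$ or $3\pmod4$.
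\end{thm}

For the invariance of $\kappa$ we use a theorem of Kempf \cite{Kempf}, which extends the result of Atiyah and Mumford on theta characteristics; see also \cite{Sorger}. We only need the following case. Let $n\equiv1\pmod 4$, let $T$ be a smooth connected curve, and let $E$ be a vector bundle on $\P^n\times T$ with a perfect symmetric form with values in the pullback of $\omega$. Then $\sum_{i<n/2}\dim H^i(E_t)$ is constant modulo $2$.

For the converse we need to move the vector $h(X)=(h^1(X),\dots,h^{n-1}(X))\in\Z^{n-1}$. Let $\varepsilon_i$ be the sum of the $i$th and the $(n-i)$th standard basis vectors. Thus $\varepsilon_i$ records the cohomology of $\Hyp(\Omega^i)$.

\begin{lem}\label{lem:moves}
Let $v=\varepsilon_i+\varepsilon_{i+1}$ with $1\leq i\leq n-2$, or let $n\equiv3\pmod 4$ and $v=\varepsilon_{(n-1)/2}$. Then the connected component of any Calabi--Yau scheme $X$ of dimension $n$ contains a Calabi--Yau scheme $X'$ with $h(X')=h(X)+v$.
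\end{lem}

\begin{proof}
We first construct a symmetric bundle $U$ on $\P^n\times\A^1$ such that $U_t$ is acyclic for $t\neq0$, while the cohomology of $U_0$ lies in degrees $1,\dots,n-1$ and has dimension vector $v$.

For $1\leq i\leq n-2$, let $E=\bigwedge^{i+1}k^{n+1}\otimes\sO(-i-1)$, which is acyclic, and form the Rees module
\[
\tilde E=\Omega^{i+1}\oplus Et\oplus Et^2\oplus\dots\subset E[t].
\]
By \eqref{eq:koszul}, it is a vector bundle on $\P^n\times\A^1$ with fiber $E$ for $t\neq0$ and fiber $\Omega^{i+1}\oplus\Omega^i$ for $t=0$. In the first case of the lemma we take $U=\Hyp(\tilde E)$. In the second case, let $i=(n-1)/2$. Then $i+1$ is even, so the wedge product is a perfect symmetric form $b\colon E\otimes E\to\omega$. The subbundle $\Omega^{i+1}$ has half the rank of $E$, and it is isotropic because $\Omega^{n+1}=0$. Hence $t^{-1}b$ is a perfect symmetric form on $\tilde E$, and we take $U=\tilde E$.

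Now let $V$ be a symmetric bundle attached to $X$ by Proposition~\ref{prop:cover}. By Lemma~\ref{lem:XV}, the schemes $X(V\oplus U_t)$ form a family of Calabi--Yau schemes over $\A^1$. The fiber at $t=1$ has the same numbers $h^i$ as $X$, so it lies in the component of $X$ by Theorem~\ref{thm:connected}. The fiber at $t=0$ is the required $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:components}]
The Euler characteristic is constant in flat families. For $n\equiv1\pmod4$, it suffices to prove that $\kappa$ is locally constant in a family $\sX\to T$ of Calabi--Yau schemes over a smooth curve. Since $h^0(\omega_{\sX_t})=1$ for all $t$, the sheaf $\omega_{\sX/T}$ is trivial locally on $T$. Also, locally on $T$ there is a finite flat morphism $\pi\colon\sX\to\P^n\times T$. Then $\pi_*\sO_\sX$ has a perfect symmetric form as in Proposition~\ref{prop:cover}, and Kempf's theorem applies.

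Conversely, suppose that $\kappa(X)=\kappa(X')$. We claim that $w=h(X)-h(X')$ is an integer combination of the vectors $v$ of Lemma~\ref{lem:moves}. There is nothing to prove if $n=1$, so let $r=\lfloor n/2\rfloor\geq1$. By Serre duality, $w_i=w_{n-i}$. Subtracting multiples of $\varepsilon_i+\varepsilon_{i+1}$ for $i=1,\dots,r-1$ in turn, we may assume that $w_i=0$ for $i<r$. If $n$ is even, this preserves the equation $\sum(-1)^iw_i=0$, so now $w=0$. If $n$ is odd, it preserves the parity of $\sum_{i\leq r}w_i$, and now $w=w_r\varepsilon_r$. For $n\equiv3\pmod4$, the vector $\varepsilon_r$ is on our list. For $n\equiv1\pmod4$, the number $w_r$ is even and $2\varepsilon_r=\varepsilon_r+\varepsilon_{r+1}$ is on our list. This proves the claim.

Separating positive and negative coefficients, we see that $h(X)$ and $h(X')$ become equal after adding suitable vectors $v$ to each. So $X$ and $X'$ lie in the same component, by Lemma~\ref{lem:moves} and Theorem~\ref{thm:connected}.

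It remains to find the values of $\kappa$. If $n\equiv2\pmod4$, the cup product on $H^{n/2}(X,\sO_X)$ is perfect and alternating, so $\chi(\sO_X)$ is even. For the existence statements we use the schemes $X(V)$ over $\P^n$, starting from $V=0$. If $n\geq4$ is even, adding $\Hyp(\Omega^1)$ or $\Hyp(\Omega^2)$ to $V$ changes $\kappa$ by $-2$ or $2$. If $4$ divides $n$, then $\Omega^{n/2}$ is a symmetric bundle under the wedge product, and adding it changes $\kappa$ by $1$. If $n\geq5$ and $n\equiv1\pmod4$, adding $\Hyp(\Omega^1)$ changes $\kappa$ by $1$.
\end{proof}

\section{Fano varieties and surfaces of general type}\label{sec:fano}

The argument for Theorem~\ref{thm:common} also applies when the dualizing sheaf is a nonzero power of a globally generated polarization.

\begin{thm}\label{thm:subcanonical}
Fix $n\geq1$, an integer $a\geq-n$, and a function $H\colon\Z\to\Z$. Consider all pairs $(X,L)$, where $X$ is a projective Cohen--Macaulay scheme of pure dimension $n$ and $L$ is an ample globally generated line bundle, such that $\omega_X\simeq L^a$ and, for all $j\in\Z$,
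\[
\dim H^0(X,L^j)=H(j),\qquad H^i(X,L^j)=0\quad(0<i<n).
\]
If there is such a pair, then there is one, $(X_0,L_0)$, with $X\dg X_0$ for all such pairs $(X,L)$.
\end{thm}

\begin{proof}
Let $V$ be given by Proposition~\ref{prop:cover}. By Horrocks' theorem it is a sum of line bundles, and their degrees are determined by $H$ and $a$. By Lemma~\ref{lem:form}, the scheme $X_0=\Spec_{\P^n}\alpha(V)$ does not depend on $(X,L)$. Let $L_0$ be the pullback of $\sO(1)$. Then $\omega_{X_0}\simeq L_0^a$ because $\alpha(V)\simeq\sHom(\alpha(V),\sL)$ as $\alpha(V)$-modules. The powers of $L_0$ and of $L$ have the same cohomology because $\alpha(V)\simeq\pi_*\sO_X$ as $\sO$-modules.
\end{proof}

\begin{cor}\label{cor:fano}
Let $k=\C$.
\begin{enumerate}
\item All smooth Fano varieties with base point free anticanonical system and a given anticanonical Hilbert polynomial degenerate to one Gorenstein scheme with ample anticanonical sheaf.
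\item All smooth projective surfaces with ample and base point free canonical system, with $q=0$, and with given $p_g$ and $K^2$ degenerate to one Gorenstein scheme with ample canonical sheaf.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:subcanonical} with $L=\omega_X^{-1}$ and $L=\omega_X$, respectively. The intermediate cohomology vanishes by the Kodaira vanishing theorem and Serre duality, together with $q=0$ in the second case. The function $H$ is then determined by the given data and the Riemann--Roch theorem.
\end{proof}

\end{document}
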